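\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\hdim}{dim_{\mathsf{H}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[$L^q$ densities of convolutions]{On Cantor sets in independent bases, self-similar measures, and the $L^q$ densities of convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the convolution of the natural measures on two missing-digit Cantor sets in multiplicatively independent bases has a density in $L^q$ for every finite $q$, as soon as the dimensions add up to more than $1$. More generally, take two homogeneous self-similar measures with algebraic parameters, the open set condition and independent contraction ratios. For each $q\in(1,\infty)$, their convolution has an $L^q$ density whenever their $L^q$ dimensions add up to more than $1$. This range is sharp up to the endpoint. If one factor is rescaled by an arbitrary real number, the convolution may be singular, but we show that its $L^q$ norm at scale $\delta$ is at most $(\log 1/\delta)^{o(1)}$. Shmerkin's theorem on $L^q$ dimensions gives $\delta^{-o(1)}$.

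The proof bootstraps Shmerkin's estimate. It uses linear forms in logarithms and the Subspace Theorem to count frequencies with few digits in both bases, and an $L^p$-improving property of long blocks of digits.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Cantor sets in independent bases}

A \emph{$p$-Cantor set} consists of the points of $[0,1]$ whose base $p$ digits belong to a given set with at least two elements. Its \emph{natural measure} is obtained by choosing these digits independently and uniformly. Let $A_1,A_2$ be Cantor sets in bases $p_1,p_2$ with $\log p_1/\log p_2\notin\Q$, let $\eta_1,\eta_2$ be their natural measures, and write $S_t(x)=tx$.

At the level of dimension, the transversality between $A_1$ and $A_2$ predicted by Furstenberg is well understood. Peres and Shmerkin \cite{PS} found the dimension of $A_1+A_2$, and Hochman and Shmerkin \cite{HS} extended this to all invariant sets and measures. Intersections were treated by Shmerkin \cite{Shm} and Wu \cite{Wu}. Shmerkin's proof shows that $\eta_1*S_t\eta_2$ has the largest possible $L^q$ dimension for all $t\neq0$ and $q<\infty$. The case $q=2$ is due to Nazarov, Peres and Shmerkin \cite{NPS}.

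When $\hdim A_1+\hdim A_2>1$, one would like to replace ``$L^q$ dimension $1$'' by ``$L^q$ density''. This is known for $t$ outside a set of dimension zero \cite[Corollary 9.4]{Shm}, by a method from \cite{SS} which requires power Fourier decay and does not identify any admissible $t$. Some exceptions do occur. For the central Cantor measures of ratios $1/3$ and $1/4$, the convolution is singular for a dense $G_\delta$ set of $t$ \cite{NPS}, and \cite{NPS} leaves open whether it is absolutely continuous for $t=1$. We show that algebraic scalings are never exceptional, for any finite $q$.

\begin{thm}\label{thm:cantor}
Suppose $\hdim A_1+\hdim A_2>1$. Then for every algebraic $t\neq0$, and in particular for $t=1$, the measure $\eta_1*S_t\eta_2$ has a density which lies in $L^q$ for all finite $q$.
\end{thm}

As a consequence, the bound in Furstenberg's intersection conjecture is attained, and it holds with no loss of $\delta^{-\e}$ in every $L^q$ average. Let $\mathcal N_\delta$ denote the largest size of a $\delta$-separated subset.

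\begin{cor}\label{cor:slices}
Let $t\ne0$ be algebraic and $\beta=\hdim A_1+\hdim A_2-1>0$. Then
\[
y\longmapsto\sup_{0<\delta<1}\delta^{\beta}\,\mathcal N_\delta\bigl(A_1\cap(y-tA_2)\bigr)
\]
is in $L^q(\R)$ for all finite $q\ge1$, and $\hdim(A_1\cap(y-tA_2))=\beta$ for a set of $y$ of positive Lebesgue measure.
\end{cor}

\subsection{Convolutions of self-similar measures}

For $i=1,2$, let $\lam_i\in(0,1)$, let $\Delta_i$ be a finitely supported probability measure on $\R$ with at least two atoms, and put
\[
\eta_i=*_{j=0}^\infty S_{\lam_i^j}\Delta_i .
\]

\noindent\textbf{Standing assumption.} The numbers $\lam_1,\lam_2$ are algebraic, $\log\lam_1/\log\lam_2\notin\Q$, and both $\eta_i$ satisfy the open set condition.

\smallskip
The open set condition implies that the sums $\sum_{j<n}\lam_i^jy_j$, $y_j\in\operatorname{supp}\Delta_i$, are distinct and $c\lam_i^n$-separated, and that the $L^q$ dimension of $\eta_i$ is
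\[
D(\eta_i,q)=\frac{\log\sum_y\Delta_i(y)^q}{(q-1)\log\lam_i};
\]
see \cite[\S6.1]{Shm}. As $q\downarrow1$ this increases to $\hdim\eta_i=H(\Delta_i)/\log(1/\lam_i)$, where $H$ is Shannon entropy. The following is our main result. It contains Theorem \ref{thm:cantor}, since $D(\eta_i,q)=\hdim A_i$ for natural measures.

\begin{thm}\label{thm:main}
Suppose that $t\neq0$ and the atoms of $\Delta_1,\Delta_2$ are algebraic. If $q\in(1,\infty)$ and
\begin{equation}\label{eq:super}
D(\eta_1,q)+D(\eta_2,q)>1,
\end{equation}
then $\eta_1*S_t\eta_2$ has a density in $L^q$. In particular, it is absolutely continuous whenever $\hdim\eta_1+\hdim\eta_2>1$.
\end{thm}

If the sum in \eqref{eq:super} is less than $1$, then so is the $L^q$ dimension of the convolution, and there is no $L^q$ density. For sets, neither homogeneity nor separation is needed.

\begin{cor}\label{cor:sets}
Let $A_1,A_2\subset\R$ be self-similar sets defined by affine maps with algebraic coefficients. Suppose that $\log|r_1|/\log|r_2|\notin\Q$ for some contraction ratios $r_1$ of $A_1$ and $r_2$ of $A_2$, and that $\hdim A_1+\hdim A_2>1$. Then $A_1+tA_2$ has positive Lebesgue measure for all algebraic $t\ne0$.
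\end{cor}

We mention two recent results for prescribed parameters. Algom, Rodriguez Hertz and Wang \cite{ARW} prove absolute continuity of supercritical convolutions when one factor is a nonlinear self-conformal measure. Nonlinearity is essential there. Kittle and Kogler \cite{KK}, following Varj\'u \cite{Var}, obtain $L^2$ and continuous densities for explicit Bernoulli convolutions with parameter close to $1$, that is, far above the critical dimension.

Our method does not reach $q=\infty$, and we do not show that $A_1+A_2$ contains an interval. Nor does it cover arbitrary closed invariant sets, for which positivity of the measure of the sum is a question of Hochman (see \cite[\S5]{GMR}).

\subsection{An estimate valid for all scalings}

Theorem \ref{thm:main} will be deduced from a bound in which $t$ and the atoms of $\Delta_i$ are arbitrary. Logarithms are to base $2$, and $\mathcal D_n$ is the family of dyadic intervals of length $2^{-n}$.

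\begin{thm}\label{thm:uniform}
Assume \eqref{eq:super}, and let $\e>0$. For all large $n$,
\[
\sum_{Q\in\mathcal D_n}(\eta_1*S_t\eta_2)(Q)^q\le 2^{(\log n)^\e}\,2^{-(q-1)n},
\]
uniformly for $t$ in compact subsets of $\R\setminus\{0\}$.
\end{thm}

The starting point of the proof is \cite[Theorem 7.2]{Shm}, which under our assumptions states that for each $t\neq 0$,
\begin{equation}\label{eq:Shm}
\sum_{Q\in\mathcal D_n}(\eta_1*S_t\eta_2)(Q)^q\le 2^{o(n)}\,2^{-(q-1)n}.
\end{equation}
The singular examples in \cite{NPS} show that $2^{(\log n)^\e}$ cannot be replaced by a constant.

\subsection{Outline of proof}

The Fourier transform of the convolution at $\xi$ is exponentially small in the number of non-zero ``digits'' of $\xi$ in the two bases. For algebraic parameters this number tends to infinity \cite{SeS}, and Stewart's argument \cite{Ste} gives about $\log n/\log\log n$ digits when $|\xi|\approx2^n$. The resulting decay is far too slow to compensate for the factor $2^{o(n)}$ in \eqref{eq:Shm}, but it does compensate for $2^{(\log n)^\e}$. The main task is therefore Theorem \ref{thm:uniform}.

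Section \ref{sec:arith} shows that frequencies with few digits repel each other. Comparing two frequencies eliminates $t$, which is why the estimates are uniform. We use Baker's theory in the manner of \cite{Ste}, and the Subspace Theorem in the spirit of the work of Corvaja and Zannier on lacunary series \cite{CZ}. The latter makes our constants ineffective.

Section \ref{sec:L2} proves an $L^2$ estimate. A few digits of each measure are set aside, which penalizes frequencies according to their number of digits. We show that the penalty pays for the ways in which frequencies can branch. Since \eqref{eq:super} may fail for $q=2$, we first disintegrate the measures according to digit counts, as in \cite{SSS}.

Section \ref{sec:Lq} passes to $L^q$. Direct interpolation with \eqref{eq:Shm} would destroy the $L^2$ gain. Instead we show that convolution with a long block of digits is $L^p$-improving, even for functions that oscillate far below the scales of the block. (For the classical $L^p$-improving property of Cantor measures, see \cite{Chr}.) A chain of blocks of geometrically increasing lengths then raises the exponent from near $1$ to near $q$ and keeps the gain. This needs $L^q$ bounds for the blocks themselves, which we obtain by induction on scales. The results stated above are deduced in Section \ref{sec:final}.

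\subsection{Notation}

We write $\|x\|$ for the distance from $x$ to $\Z$, $e(x)=e^{2\pi ix}$, $\wh\nu(\xi)=\int e(\xi y)\,d\nu(y)$, and $h$ for the absolute logarithmic height. Positive constants $c,C$ may change from line to line. They may depend on $\lam_i$, $\Delta_i$ and on fixed parameters such as exponents, but not on scalings unless we say so. Given a large number $n$, we always put
\[
l=\lceil C_1\log n\rceil,\qquad \LL=\log l,\qquad \Lambda=l^2,
\]
where $C_1\ge1$ is the constant fixed in Lemma \ref{lem:bad}.

\section{Frequencies with few digits in two bases}\label{sec:arith}

\subsection{Preliminaries}

Fix real algebraic numbers $\theta_1,\theta_2>1$ with $\log\theta_1/\log\theta_2\notin\Q$, and let $P_i\in\Z[X]$ be their minimal polynomials. Let $\omega>0$ be smaller than $1/(2\theta_1)$ and than the reciprocals of the $\ell^1$ norms of $P_1,P_2$. Given $a_1,a_2>0$, let $\Gamma_i=\{a_i\theta_i^j:j\in\Z\}$. For an interval $I$, let $\Gamma(I)$ be the disjoint union of the sets $\{x\in\Gamma_i:\log x\in I\}$. Except in Lemma \ref{lem:stewart}, no constant depends on $a_1,a_2$.

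\begin{defn}
A frequency $\xi\ne0$ is \emph{born} at time $-\log|\xi|$. The \emph{cost} of $\xi\in\R$ on $I$ is
\[
\kappa_I(\xi)=\sum_{x\in\Gamma(I)}\|x\xi\|^2 ,
\]
and $\xi$ is \emph{quiet} on $I$ if $\|x\xi\|<\omega$ for all $x\in\Gamma(I)$. We also put
\[
K(\sigma,m)=\kappa_{[\sigma,\sigma+m)}(2^{-\sigma}),\qquad K^*(s,m)=\inf_{\sigma\in\R}\bigl(K(\sigma,m)+|\sigma-s|\bigr).
\]
\end{defn}

Note that $\kappa_I(\xi-\xi')\le2\kappa_I(\xi)+2\kappa_I(\xi')$. The largest $x\in\Gamma_1$ with $x|\xi|\le1/2$ satisfies $\|x\xi\|>\omega$. Hence
\begin{equation}\label{eq:quiet}
\text{if $\xi$ is born before $b$ and is quiet on $[a,b)$, then it is born before $a+C$.}
\end{equation}

Let $x\in\Gamma_i$ and $P_i=\sum c_jX^j$, and let $[y]$ be the integer nearest to $y$. Define $e_x(\xi)=\sum_jc_j[\theta_i^jx\xi]$. Since $P_i(\theta_i)=0$, this is a bounded integer, and it vanishes unless $\|\theta_i^jx\xi\|\ge\omega$ for some $0\le j\le\deg P_i$. Write $P_i=(X-\theta_i)\sum c_j'X^j$ and $F_x=\sum c'_j[\theta_i^jx\xi]$. Then $e_x=F_{\theta_ix}-\theta_iF_x$, while $F_x=P_i'(\theta_i)x\xi+O(1)$ and $F_x=0$ for small $x$. Telescoping gives
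\begin{equation}\label{eq:expansion}
\sum_{x\in\Gamma_i,\ \log x\le y}\frac{e_x(\xi)}{x}=\theta_iP_i'(\theta_i)\,\xi+O(2^{-y}).
\end{equation}
Each $x$ with $e_x(2^{-\sigma})\ne0$ is called a \emph{digit of $\sigma$ at depth} $\log x-\sigma$. The number of digits at depths in $[m,m']$ is at most $C\kappa_{[\sigma+m,\sigma+m'+C)}(2^{-\sigma})$, and it is zero if $2^{-\sigma}$ is quiet on that interval.

Let $x_i$ be the least element of $\Gamma_i$ with $x_i\ge2^\sigma$, and set
\begin{equation}\label{eq:X}
X_i(m)=\sum_{x\in\Gamma_i,\ \log x\le\sigma+m}e_x(2^{-\sigma})\frac{x_i}{x}=\theta_iP_i'(\theta_i)\,x_i2^{-\sigma}+O(2^{-m}).
\end{equation}
This is a sum of terms $e\theta_i^{-j}$, with bounded integers $e$ and $-C\le j\le Cm$. For $m\ge C$ we have $|X_i(m)|\asymp1$ and $h(X_i(m))\le Cm$. If $\sigma'$ is a second time, at distance $w$ from $\sigma$, and primes denote the objects attached to it, then
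\begin{equation}\label{eq:pair}
X_1(m)X_2'(m)-\tau X_2(m)X_1'(m)=O(2^{-m}),\qquad \tau=\frac{x_1x_2'}{x_2x_1'}=\theta_1^{j_1}\theta_2^{j_2}.
\end{equation}
Here $\tau\asymp1$ and $|j_i|=w/\log\theta_i+O(1)$. The logarithmic embedding maps the group generated by $\theta_1,\theta_2$ onto a lattice of rank two, so
\begin{equation}\label{eq:height}
h(\theta_1^{j_1}\theta_2^{j_2})\asymp|j_1|+|j_2|.
\end{equation}

We use two results from Diophantine approximation. The first is a special case of Matveev's bound for linear forms in logarithms \cite[Corollary 2.3]{Mat}.

\begin{thm}\label{thm:Baker}
Let $\zeta>0$ lie in a fixed real number field, and let $m\ge\max(h(\zeta),1)$. If $w\ge\max(|j_1|,|j_2|,2m)$ and $\theta_1^{j_1}\theta_2^{j_2}\zeta\ne1$, then
\[
|\theta_1^{j_1}\theta_2^{j_2}\zeta-1|\ge2^{-Cm\log(w/m)}.
\]
\end{thm}

The second is Evertse's consequence of the Subspace Theorem.

\begin{thm}\label{thm:Evertse}
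Let $d=[\Q(\theta_1,\theta_2):\Q]$. Given $N$ and $\e>0$ there is $C'$ with the following property. Let $z_1,\dots,z_N$ be numbers of the form $z_j=y_j\theta_1^{b_j}\theta_2^{b_j'}$, with $y_j\in\Z[\theta_1^{\pm1},\theta_2^{\pm1}]$ and $b_j,b_j'\in\Z$, no non-empty subsum of which vanishes. Then
\[
\log\Bigl|\sum_j z_j\Bigr|\ge\max_j\log|z_j|-d\sum_jh(y_j)-\e\max_jh(z_j)-C'.
\]
\end{thm}

This follows from \cite[Theorem 2]{Eve} after clearing denominators by an $S$-unit. Take for $S$ a finite set of places for which $\theta_1,\theta_2$ are $S$-units, and for $T$ the given real place. The product of the normalized absolute values of $z_j$ over $S$ is then at most $2^{h(y_j)}$.

\subsection{Repulsion}

In this subsection $\sigma,\sigma'$ are two times at distance $w$.

\begin{lemma}\label{lem:baker}
If $m\ge C$ and $w\ge Cm$, then one of $\sigma,\sigma'$ has a digit at a depth in $(m,Cm\log(w/m)]$.
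\end{lemma}

\begin{proof}
Suppose that neither has a digit at a depth in $(m,m']$. Then $X_i(m)=X_i(m')$, and likewise for $\sigma'$. By \eqref{eq:pair}, the number $\zeta=X_2X_1'/(X_1X_2')$ satisfies $\tau\zeta=1+O(2^{-m'})$ and $h(\zeta)=O(m)$. If $w/m$ is large, then $\tau\zeta\ne1$ by \eqref{eq:height}. Theorem \ref{thm:Baker} gives $m'=O(m\log(w/m))$.
\end{proof}

\begin{lemma}\label{lem:subspace}
For each $k\ge1$ there is $L\in[2,Ck^2]$ such that the following holds for all $R$ and all $m\ge m_0(k,R)$. If $CLm\le w\le Rm$, then one of $\sigma,\sigma'$ has more than $k$ digits at depths in $(m,Lm]$.
\end{lemma}

\begin{proof}
Suppose not. Then $X_i(Lm)$ is $X_i(m)$ plus at most $k$ terms $e\theta_i^{-j}$, and likewise for $\sigma'$. So each of $X_1(Lm)X_2'(Lm)$ and $X_2(Lm)X_1'(Lm)$ is a sum of at most $(k+1)^2$ terms as in Theorem \ref{thm:Evertse}, with $h(y_j)=O(m)$. From each of the two sums, delete vanishing subsums until none is left. Both sums have size $\asymp1$, so each retains a term of size at least $c/k^2$.

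Every subsum of either sum has height $O(Lm)$. If $w/(Lm)$ is large, \eqref{eq:height} shows that $\tau$ is not a quotient of two such subsums. Hence the left-hand side of \eqref{eq:pair}, taken at depth $Lm$ and expanded in this way, has no vanishing subsum. Its terms have height $O((R+L)m)$. By Theorem \ref{thm:Evertse} with $\e=1/(R+L)$, it has size at least $2^{-C_2k^2m}$ for large $m$, where $C_2\ge1$ is independent of $k,L,R$. For $L=2C_2k^2$ this contradicts \eqref{eq:pair}.
\end{proof}

\begin{lemma}\label{lem:repulsion}
For every $A\ge1$ there are $m_0$ and a power of two $B\ge2$ such that, if $r\ge1$ and $wB^{-r}\ge m_0$, then one of $\sigma,\sigma'$ has at least $A\sqrt r\log B$ digits at depths in $(wB^{-r},w]$.
\end{lemma}

\begin{proof}
Choose $k$ in Lemma \ref{lem:subspace} with $k\ge4A\log L$, and then $B\ge(CL)^2$. The range $(wB^{-r},w]$ contains $\lfloor r\log B/\log(Cr\log B)\rfloor$ disjoint ranges to which Lemma \ref{lem:baker} applies. This proves the claim for $r$ larger than some $r_1(A,B)$. For $r\le r_1$, it contains at least $r\log B/(2\log L)$ disjoint ranges to which Lemma \ref{lem:subspace} applies with $R=B^{r_1}$. So one of the two times has at least $kr\log B/(4\log L)\ge Ar\log B$ digits there.
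\end{proof}

The next proposition is the main arithmetic input. What matters is that $\e$ is arbitrary.

\begin{prop}\label{prop:sparse}
Let $\e>0$, let $n$ be large, and let $C_\e\le m\le m'\le n$ and $k\ge0$. In any interval of length $m'$, the times with at most $k$ digits at depths in $(m,m']$ can be covered by $2^{\e k+C_\e\LL^2}$ intervals of length $m$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:repulsion} with $A$ large, and assume $m\ge m_0$. Put $w_j=m'B^{-j}$, and let $J$ be the largest index with $w_J\ge m$. For a time $\sigma$ as in the statement, let $k(j,j')$ be its number of digits at depths in $(w_{j'},w_j]$. Call $r\in\{1,2,4,\dots\}$ \emph{admissible at $j$} if
\[
j+2r\le J\quad\text{and}\quad k(j,j+2r)<A\sqrt r\log B .
\]
If $r$ is admissible at $j$ for two times at distance $w\le w_j$, then $w\le w_{j+r}$. Indeed, otherwise $(wB^{-r},w]\subset(w_{j+2r},w_j]$, contrary to Lemma \ref{lem:repulsion}.

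We attach a record to $\sigma$. Start with $j=0$, and repeat the following while $j\le J-2$. If some $r$ is admissible at $j$, record the largest one and replace $j$ by $j+r$. Otherwise, record which of $B$ equal parts of the current interval contains $\sigma$, and replace $j$ by $j+1$. Here the current interval is an interval of length $w_j$, determined by the record so far, that contains all times with this record. It exists by induction and the previous paragraph. The complete record therefore locates $\sigma$ in an interval of length at most $B^2m$.

At a step of the second kind, $k(j,j+2)\ge A\log B$. So there are at most $2k/(A\log B)$ such steps. At a step of the first kind with a given $r$, either $j+4r>J$ or $k(j,j+4r)\ge A\sqrt r\log B$. The values of $j$ at these steps are $r$-separated, so there are at most $4+4k/(A\sqrt r\log B)$ of them, and none if $r>J$. A prefix code with $1+\log B$ bits for a step of the second kind and $2+\log r$ bits for one of the first kind describes the record in $O(k/A+\log^2(J+2))$ bits, with an absolute implied constant. Since $J\le\log n$, the claim follows.
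\end{proof}

\subsection{Bad and resonant times}

We collect the consequences needed later. Throughout, $n$ is large.

\begin{defn}
An integer $s$ is \emph{$k_0$-bad} if $K^*(s,l)\le k_0$. It is \emph{$m$-resonant} if some frequency born in $[s-2m,s+2m]$ is quiet on $[s+m,s+\Lambda m/2)$.
\end{defn}

\begin{lemma}\label{lem:bad}
If $C_1$ is large enough and $1\le k_0\le l$, then an interval of length $n$ contains at most $2^{Ck_0\log(2l/k_0)}$ times that are $k_0$-bad.
\end{lemma}

\begin{proof}
A bad time is within $k_0+1$ of a time $\sigma$ with $O(k_0)$ digits at depths up to $l$. For such $\sigma$, the pair $(X_1(l),X_2(l))$ takes at most $2^{Ck_0\log(2l/k_0)}$ values. If two times at distance at most $2n$ give the same pair, then $\tau=1+O(2^{-l})$ by \eqref{eq:pair}. By Theorem \ref{thm:Baker}, either $|\tau-1|\ge n^{-C}$ or $\tau=1$. For large $C_1$ the latter holds, so $j_1=j_2=0$ and the two times are at bounded distance.
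\end{proof}

\begin{lemma}\label{lem:resonant}
Let $m\ge\Lambda$.
\begin{enumerate}
\item[(i)] The $m$-resonant times in an interval of length $n$ lie in an interval of length $Cm$.
\item[(ii)] If $s$ is not $m$-resonant, $a'\le s+m$ and $b\ge s+\Lambda m/2$, then no frequency born in $[s-2m,b)$ is quiet on $[a',b)$.
\item[(iii)] If $J\le\Lambda$ and $s$ is not $\Lambda^j$-resonant for any $1\le j<J$, then $K^*(s,\Lambda^J)\ge\omega^2(J-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $m$-resonant time is within $2m$ of a time with no digits at depths in $(3m,\Lambda m/4]$. Since $\Lambda/\log n\to\infty$, Lemma \ref{lem:baker} gives (i). Part (ii) follows from \eqref{eq:quiet}. For (iii), if $|\sigma-s|\le\Lambda$, then $2^{-\sigma}$ has cost at least $\omega^2$ on each interval $[s+\Lambda^j,s+\Lambda^{j+1}/2)$, $1\le j<J$.
\end{proof}

\begin{lemma}\label{lem:sum}
Fix $\e>0$, and let $2^{\LL^3}\le m\le n$. If $I$ has length at most $m^{1+4/\LL^2}$, then
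\[
\sum_{s\in I\cap\Z}2^{-\e K^*(s,m)}\le2^{\LL^3}.
\]
\end{lemma}

\begin{proof}
Let $k\ge1$ be an integer. If $K^*(s,m)<k$, then $s$ is within $k$ of a time with $O(k)$ digits at depths in $(0,m/2]$. If $k\le c\log m/\LL$, then Lemma \ref{lem:baker}, applied to disjoint ranges of depths, shows that any two such times are within $m$ of each other. For larger $k$, the $k$-neighborhood of $I$ is covered by $2^{\e k/4}$ intervals of length $m/2$. In both cases Proposition \ref{prop:sparse} shows that the number of $s\in I$ with $K^*(s,m)<k$ is at most $2^{\e k/2+C\LL^2}$. Now sum over $k$.
\end{proof}

The last lemma is Stewart's argument \cite{Ste}. It is the only place where the scaling must be algebraic.

\begin{lemma}\label{lem:stewart}
If $a_1/a_2$ is algebraic, then $K^*(s,n)\ge c\log n/\LL$ whenever $n\le|s|\le4n$ and $n$ is large. The constants may depend on $a_1,a_2$.
\end{lemma}

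\begin{proof}
Let $|\sigma-s|\le\log n$ and $C\le m\le n/C$, and suppose $\sigma$ has no digits at depths in $(m,m']$. Dividing the two identities \eqref{eq:X} gives $\theta_1^{j_1}\theta_2^{j_2}\zeta=1+O(2^{-m'})$, where $|j_i|\asymp n$ and $\zeta$ is a fixed algebraic multiple of $X_2(m)/X_1(m)$. As in Lemma \ref{lem:baker}, we get $m'\le Cm\log n$. So $\sigma$ has at least $c\log n/\LL$ digits at depths in $(0,n/2]$.
\end{proof}

\section{An $L^2$ estimate}\label{sec:L2}

From now on we assume \eqref{eq:super}. In particular $\hdim\eta_1+\hdim\eta_2>1$.

\subsection{A random decomposition}

Fix a large integer $N_0$, let $\theta_i=\lam_i^{-N_0}$, and group the digits of $\eta_i$ into words of length $N_0$: put $\Delta_i'=*_{j=0}^{N_0-1}S_{\lam_i^j}\Delta_i$. Given scalings $t_1,t_2>0$ and an interval $I=[a,b)$, possibly with $a=-\infty$, define
\[
\mu_I=*_{i=1}^2\ *_{x\in t_i\theta_i^{\Z},\ \log x\in I}\ S_x\Delta_i' .
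\]
This measure is supported in $[-C2^b,C2^b]$. For $j=1,2,3$, let $\rho_I^j$ be the convolution factor of $\mu_I$ formed by the $j$-th letter of each word. Condition the remaining $N_0-3$ letters of each word on the number of times that each atom of $\Delta_i$ appears among them. The law of their contribution becomes a random measure $\nu_I^0$, and
\[
\mu_I=\EE\,[\nu_I*\rho_I^3],\qquad\text{where }\nu_I=\nu_I^0*\rho_I^1*\rho_I^2.
\]
Disjoint intervals give independent measures. After the conditioning, the last $N_0-3$ letters of a word of $\eta_i$ are uniformly distributed on a set of random size $V_i$, and $\EE\log V_i=N_0H(\Delta_i)-O(\log N_0)$. We fix $N_0$ so that $\sum_i\EE\log V_i/\log\theta_i>1$. Differentiating at $\alpha=0$, we can then fix $\alpha\in(0,1)$ with
\begin{equation}\label{eq:alpha}
\chi:=\frac\alpha2+\sum_{i=1}^2\frac{\log\EE V_i^{-\alpha/2}}{\log\theta_i}<0.
\end{equation}

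If $b_i>0$ is the difference of two atoms of $\Delta_i$, then $|\wh\Delta_i(y)|\le2^{-c\|b_iy\|^2}$. Let $\kappa^j$ be the cost from Section \ref{sec:arith} with $a_i=t_ib_i\lam_i^{j-1}$. Then, for some $\gamma>0$,
\begin{equation}\label{eq:noise}
|\wh{\rho_I^j}|\le|\wh{\rho_I^j}|^\alpha\le C\,2^{-2\gamma\kappa_I^j}\qquad(j=1,2,3).
\end{equation}

Call a finite set $X\subset\R$ \emph{$I$-separated} if the differences of its distinct points are all born in $I$. A \emph{weight} is a family of random functions $W_I:\R\to[0,1]$ such that, for adjacent intervals $I,J$, the functions $W_I,W_J$ are independent and $W_{I\cup J}=W_IW_J$. For a non-random set $\Omega\subset\R$, put
\[
Z_W(I,\Omega)=\EE\sup\bigl\{\|W_I\|_{\ell^{2/\alpha}(X)}:X\subset\Omega\text{ is $I$-separated}\bigr\}.
\]
We omit $\Omega$ when it is $\R$, and write $Z_W(n)$ for the supremum of $Z_W(I)$ over $|I|\le n$ and all scalings. Clearly $Z_W(I,\Omega)$ is subadditive in $\Omega$ and is at most $2^{|I|+1}$. For adjacent $I=[a,b)$ and $J=[b,b')$,
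\begin{equation}\label{eq:submult}
Z_W(I\cup J,\Omega)\le2\,Z_W(I,\Omega)\,Z_W(J,\Omega).
\end{equation}
To see this, cut $\R$ into half-open intervals of length $2^{-b}$. The points of $X$ in each one form a $J$-separated set. Choosing in each a point of $X$ that maximizes $W_I$ gives a union of two $I$-separated sets.

Our goal in this section is the following.

\begin{thm}\label{thm:L2}
Let $Z=Z_W$ for the weight $W_I=|\wh\nu_I|^\alpha$. Then $\log Z(n)\le(\log n)^{o(1)}$.
\end{thm}

For a measure $\nu$, write $Y(\nu,I)=\sup_X\|\wh\nu\|_{\ell^2(X)}$, with $X$ ranging over $I$-separated sets. Thus $Z(I)=\EE\,Y(\nu_I,I)^\alpha$, and
\begin{equation}\label{eq:intY}
\int_Q|\wh\nu|^2\le2^{1-b}\,Y(\nu,[a,b))^2\quad\text{for every interval $Q$ of length }2^{-a}.
\end{equation}
We will also use the large sieve inequality: if $f$ is supported in $[-C2^b,C2^b]$ and $X$ is $2^{-b}$-separated, then $\sum_X|\wh f|^2\le C'2^b\|f\|_2^2$.

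We begin with a subexponential bound, following \cite{NPS}.

\begin{lemma}\label{lem:start}
For $W^0_I=|\wh{\nu_I^0}|^\alpha$ we have $\log Z_{W^0}(n)=o(n)$.
\end{lemma}

\begin{proof}
Let $I=[a,b)$ and $\nu=\nu_I^0$. The large sieve, applied to the convolution of $e(\xi_0\,\cdot)\nu$ with $2^{-a}\mathbf 1_{[0,2^{a-1}]}$ for some $\xi_0\in X$, gives
\[
Y(\nu,I)^2\le C2^{b-a}(\nu\times\nu)\{|y-y'|\le2^a\}.
\]
Take $t_1=1$ and $t_2=v\in[1,\theta_2)$. Given the conditioning, the difference of two independent samples from $\nu^0_{(-\infty,0)}$ has the form $U_1+vU_2$, where $U_i$ comes from $\eta_i$ and does not depend on $v$. Let $\PP'$ denote the conditional probability. Then
\[
Z_{W^0}([-n,0))\le C\Psi_n(v),\qquad\Psi_n(v)=\EE\bigl(2^n\,\PP'(|U_1+vU_2|\le C2^{-n})\bigr)^{\alpha/2}.
\]
Put $\Pi_m=\PP'(|U_1|,|U_2|\le2^{-m})$. By the open set condition, $\Pi_m$ is at most a constant times the product of $V_i^{-1}$ over the first $\lfloor m/\log\theta_i\rfloor$ words of each $\eta_i$. So $\EE(2^m\Pi_m)^{\alpha/2}\le C2^{\chi m}$. If $\max|U_i|\ge2^{-m}$, then the set of $v\in[1,\theta_2]$ with $|U_1+vU_2|\le C2^{-n}$ has measure $O(2^{m-n})$. By concavity and \eqref{eq:alpha},
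\[
\int_1^{\theta_2}\Psi_n(v)\,dv\le C\,\EE\Bigl(1+\sum_{m\ge0}2^m\Pi_m\Bigr)^{\alpha/2}\le C,
\]
independently of $n$.

Now let $n$ be a multiple of $\log\theta_1$. For arbitrary scalings, cut a long interval $I$ into two end pieces of length at most $n$ and pieces $[b_j-n,b_j)$ with $2^{b_j}\in t_1\theta_1^\Z$. After rescaling, the $j$-th piece is of the form just considered, with $\log v_j$ following an irrational rotation of $\R/(\log\theta_2)\Z$. The function $\Psi_n$ is bounded and upper semicontinuous on $[1,\theta_2]$. By unique ergodicity, the average of the $\Psi_n(v_j)$ is at most $C$ once $|I|$ is large in terms of $n$, uniformly in the scalings. By \eqref{eq:submult} and the inequality of means, $\log Z_{W^0}(I)\le C|I|/n+Cn$. Since $n$ can be arbitrarily large, the lemma follows.
\end{proof}

\subsection{Branching away from bad times}

\begin{prop}\label{prop:tree}
Let $\kappa$ be a cost, let $W$ be a weight, and let $n$ be large. Suppose $Z_W(l)\le2^E$, where $E\ge0$ and $k_0\ge\max(\LL^3,40E/\gamma)$. Let $|I|\le n$, and suppose that no difference of two points of $\Omega$ is born at a time $\sigma\in I$ with $\lfloor\sigma\rfloor$ $k_0$-bad. Then
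\[
Z_{W2^{-\gamma\kappa}}(I,\Omega)\le2^{2E+3}.
\]
\end{prop}

\begin{proof}
We may assume $|I|\ge2l$. Starting from the left, cut $I$ into \emph{cells} of length $l$ and a remainder of length in $[l,2l)$. Let $J_0$ be the union of the cells. A cell $[y,y+l)$ is \emph{marked} for $\xi$ if $\kappa_{[y,y+2l)}(\xi)>k_0/5$. If $\xi-\xi'$ is born at a time $\sigma$ in a cell that is marked for neither, then $K(\sigma,l)\le4k_0/5$, so $\lfloor\sigma\rfloor$ is bad. Therefore
\begin{equation}\label{eq:nobranch}
\text{for $\xi,\xi'\in\Omega$, $\xi-\xi'$ is not born in a cell that is marked for neither.}
\end{equation}
For a union $J$ of consecutive cells, let $r_J(\xi)$ be the number of marked cells in $J$, and put
\[
W'_J=W_J\,2^{-\gamma\kappa_J/2}z^{r_J},\qquad z=2^{-\gamma k_0/20}.
\]
Since $r_{J_0}k_0/5\le2\kappa_I$, we have $W_I2^{-\gamma\kappa_I}\le W'_{J_0}W_{I\setminus J_0}$. By \eqref{eq:submult}, it suffices to show that $Z_{W'}(J_0,\Omega)\le2$. The frequencies with no marks contribute at most $1$, by \eqref{eq:nobranch}.

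Bisect the set of cells repeatedly, as evenly as possible, and call the resulting intervals \emph{nodes}. The lengths of the nodes in one generation differ by a factor of at most $2$. For a node $J$, let
\[
\Phi(J)=Z_{W'}(J,\{\xi\in\Omega:r_J(\xi)\ge1\}).
\]
It remains to prove that $\Phi(J_0)\le1$.

Fix $J$ and an integer $k\ge0$. Call a node $N\subset J$ \emph{$k$-open} if some frequency born in $N$ has cost at most $4k$ on $[\sup N,\sup J)$. In particular, $J$ is $k$-open. We claim that there are at most $2^{\gamma k/4+C\LL^2}$ such nodes. Consider a generation with lengths in $[m/2,m]$, and let $\sigma\in N$ be the birth time of such a frequency. Those with $\sup J-\sigma<2m$ account for $O(1)$ nodes. If $\sup J-\sigma\in[2m',4m')$, where $m'=2^jm$, $j\ge0$, then $\sigma$ has $O(k)$ digits at depths in $(m,m']$, and Proposition \ref{prop:sparse} applies. Summing over $j$ and over the generations proves the claim.

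For $\xi$ with a mark in $J$, let $J'$ be the smallest node containing all of its marks in $J$, and let $k=\lceil\kappa_J(\xi)-\kappa_{J'}(\xi)\rceil$. We sort these $\xi$ into classes of two kinds.

If $J'$ is $k$-open, the class is given by the pair $(k,J')$. By \eqref{eq:nobranch}, a $J$-separated subset of the class is $J'$-separated. If $J'$ is a cell, the class contributes at most $2^{-\gamma(k-1)/2}z2^E$ to $\Phi(J)$. Otherwise both halves $J'_\pm$ of $J'$ contain marks, and it contributes at most $2^{-\gamma(k-1)/2}\cdot2\Phi(J'_-)\Phi(J'_+)$.

If $J'$ is not $k$-open, let $N$ be the largest node with $J'\subset N\subset J$ which is not $k$-open. Its parent is $k$-open, and the class is given by $(k,N)$. The difference of two points of the class has cost at most $4k$ on $[\sup N,\sup J)$, so it is not born in $N$. By \eqref{eq:nobranch} it is not born in $J\setminus N$ either. So a $J$-separated subset has at most one point, and the class contributes at most $2^{-\gamma(k-1)/2}z$.

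Summing over all classes, we obtain, with $A=2^{C\LL^2}$,
\[
\Phi(J)\le A\Bigl(z2^E+\max_{J'\subset J}\Phi(J'_-)\Phi(J'_+)\Bigr).
\]
The assumption on $k_0$ gives $4A^2z2^E\le1$. By induction on the size of $J$, we get $\Phi(J)\le2Az2^E\le1$.
\end{proof}

\subsection{Additive relations among frequencies of small cost}

The next lemma is an analog of Bonami's inequality for polynomials of low degree \cite{Bon}, with the cost in the role of the degree. Its corollary is of the type of Chang's lemma \cite{Cha}.

\begin{lemma}\label{lem:bonami}
Let $B=[a',b)$, $k\ge1$ and $r\ge2$. Let $X$ be a finite set on which $\kappa_B\le k$, such that no difference of two distinct points of $X$ is quiet on $B$. Then, for any $f:X\to[0,\infty)$ and any fixed choice of signs,
\[
\sum_{|\pm\xi_1\pm\dots\pm\xi_{2r}|\le\omega2^{-b}/8}f(\xi_1)\cdots f(\xi_{2r})\le r^{Crk}\|f\|_2^{2r}.
\]
\end{lemma}

\begin{proof}
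Order $\Gamma(B)$, and define its subsets
\[
S(\xi)=\{x:\|x\xi\|\ge\omega/2\},\qquad S^*(\xi)=\{x:\|x\xi\|\ge\omega/(8r)\}.
\]
With $k'=\lceil4k/\omega^2\rceil$, we have $|S(\xi)|\le k'$ and $|S^*(\xi)|\le16r^2k'$. For a tuple in the sum and $x\in\Gamma(B)$ we have $\|\sum\pm x\xi_i\|\le\omega/8$. Hence each $x\in S(\xi_i)$ belongs to $S^*(\xi_j)$ for some $j\ne i$. We say that $x$ \emph{points to} the least such $j$.

Cut $\R/\Z$ into $O(1)$ arcs of length less than $\omega$. The \emph{pattern} of the tuple records, for each $i$ and each successive element $x$ of $S(\xi_i)$, the arc containing $x\xi_i$, the index $j$ to which $x$ points, and the rank of $x$ in $S^*(\xi_j)$. It does not record $x$. For given $i$ and $j$ the ranks increase, so they can be recovered from the sequence of indices and the unordered set of pairs (index, rank). The latter is a subset of size at most $k'$ of a set of size $32r^3k'$. So there are at most $r^{Crk}$ patterns.

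Fix a pattern whose contribution $T$ is positive. Choose a tuple with this pattern with probability $\prod f(\xi_i)/T$. Let $S_i^-$ and $S_i^+$ be the sets of elements of $S(\xi_i)$ that point to smaller and to larger indices. Together they determine $\xi_i$, because two points with the same set $S$ and the same arcs have a quiet difference. So $H(\xi_i)\le H(S_i^-)+H(S_i^+)$. Now $S_i^-$ is a function of $\xi_i$, and also a function of $(\xi_j)_{j<i}$. The chain rule, in increasing and in decreasing order, gives
\[
H(\xi_1,\dots,\xi_{2r})\le\sum_i\bigl(H(\xi_i)-H(S_i^{\mp})\bigr).
\]
Averaging the two bounds, $H(\xi_1,\dots,\xi_{2r})\le\frac12\sum_iH(\xi_i)$. By Jensen's inequality,
\begin{align*}
\log T&=H(\xi_1,\dots,\xi_{2r})+\sum_i\EE\log f(\xi_i)\\
&\le\frac12\sum_i\bigl(H(\xi_i)+\EE\log f(\xi_i)^2\bigr)\le r\log\|f\|_2^2.\qedhere
\end{align*}
\end{proof}

\begin{cor}\label{cor:chang}
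Let $X,B,k$ be as in Lemma \ref{lem:bonami}, and suppose that $X$ is $I$-separated, where $I=[a,b)$. Then, for every probability measure $\nu$ and every even $r\ge2$,
\[
\|\wh\nu\|_{\ell^2(X)}\le r^{Ck}\,Y(\nu,I)^{1/r}.
\]
\end{cor}

\begin{proof}
Let $g(y)=\sum_X\overline{\wh\nu(\xi)}e(\xi y)$ and $\Sigma=\sum_X|\wh\nu|^2=\int g\,d\nu$. Expand the right-hand side of $\Sigma^r\le\int|g|^r\,d\nu$. The frequencies that appear have size at most $r2^{-a}$. Group them into intervals $Q$ of length $\omega2^{-b}/8$, and note that $\sum_Q\sup_Q|\wh\nu|^2\le CrY(\nu,I)^2$. Cauchy--Schwarz and Lemma \ref{lem:bonami} give $\Sigma^{2r}\le CrY(\nu,I)^2\,r^{Crk}\Sigma^r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:L2}}

We will use the following observation twice.

\begin{lemma}\label{lem:recursion}
Let $G\ge0$ be non-decreasing. Suppose that for each $\delta>0$ and all large $n$, $G(n)\le(\log n)^\delta\bigl(G(2^{(\log n)^\delta})+1\bigr)$. Then $G(n)\le(\log n)^{o(1)}$.
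\end{lemma}

\begin{proof}
The case $\delta=1/3$ and induction give $G(n)=O(\log n)$. Substituting this back gives $G(n)=O((\log n)^{2\delta})$ for every $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Bad times refer to $\kappa^1$, and resonant times to $\kappa^2$. If $I$ meets $M$ unit intervals $[s,s+1)$ with $s$ bad, we can cut them out. Then Proposition \ref{prop:tree} and \eqref{eq:submult} give
\begin{equation}\label{eq:cut}
\log Z_{W2^{-\gamma\kappa^1}}(I)\le C(M+1)(E+1).
\end{equation}
Apply this first to $W^0$. By Lemma \ref{lem:start} we may take $k_0=o(l)$, so $M=n^{o(1)}$ by Lemma \ref{lem:bad}. Hence $\log Z_{W^02^{-\gamma\kappa^1}}(n)\le n^{o(1)}$.

Now fix a small $\delta>0$. The bound just proved allows us to apply Proposition \ref{prop:tree} to the weight $W^02^{-\gamma\kappa^1}$, with $k_0=l^\delta$ and $E=l^{\delta/2}$. Put $W^1=W^0|\wh{\rho^1}|^\alpha$. By \eqref{eq:noise},
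\begin{equation}\label{eq:gap}
Z_{W^1}(I,\Omega)\le C2^{2E}
\end{equation}
for $I,\Omega$ as in that proposition. Let $r=2\lceil2^{l^{2\delta}}\rceil$. By Lemma \ref{lem:bad} and \eqref{eq:cut}, an interval of length $n$ has at most $r$ bad times, and $Z_{W^1}(n)\le2^r$.

Finally, let $W=W^12^{-\gamma\kappa^2}$. Since $Z\le CZ_W$, it suffices to bound $Z_W$. Put $J=\lceil l^{5\delta}\rceil$ and $L=\Lambda^{2J}$. Let $I=[a,b)$ have integer endpoints and length in $[L,n]$, and suppose that it contains no $\Lambda^j$-resonant time for $1\le j<2J$. We claim that
\begin{equation}\label{eq:claimL2}
Z_W(I)\le C2^{2E}Z_W(L).
\end{equation}

The frequencies with $\kappa^2_I(\xi)>r/\gamma$ contribute at most $1$. Let $\xi$ be any other frequency. Call a bad time $s\in[a,b-L)$ \emph{active} for $\xi$ if
\[
\kappa^2_{[s,s+\Lambda^J)}(\xi)\ge k_1:=\omega^2(J-1)/4.
\]
A frequency born in $[s,s+1)$ is not quiet on any $[s+\Lambda^j,s+\Lambda^{j+1})$, $1\le j<J$, so it has cost at least $4k_1$ on $[s,s+\Lambda^J)$. Hence it is not the difference of two frequencies for which $s$ is inactive.

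Let $\varrho=\log(r/\gamma)/J=O(l^{-3\delta})$, so that $(1+\varrho)^J\ge r/\gamma$. If $s$ is active, there is therefore $j\in[J,2J)$ with
\[
\kappa^2_{[s+\Lambda^j,s+\Lambda^{j+1})}(\xi)\le\varrho\,\kappa^2_{[s,s+\Lambda^j)}(\xi).
\]
Take the first active $s$ and the least such $j$. Call $[s,s+\Lambda^{j+1})$ a \emph{piece}, and let $k$ be the cost of $\xi$ on it, rounded up. Repeat with the first active time to the right of the piece, and so on. The \emph{type} of $\xi$ is the resulting list of triples $(s,j,k)$.

Let $\Omega$ be the set of frequencies of one type. For a piece $I'$, Lemma \ref{lem:resonant}(ii) allows us to use Corollary \ref{cor:chang} with $B=[s+\Lambda^j,s+\Lambda^{j+1})$. Together with Jensen's inequality, it gives
\[
Z_W(I',\Omega)\le2^{-\gamma(k-1)}\,r^{C(\varrho k+1)}Z_{W^1}(n)^{1/r}\le2^{-\gamma k/2},
\]
because $\varrho\log r=O(l^{-\delta})$ and $\log r=o(k_1)$. In each component of the complement of the pieces in $[a,b-L)$, all bad times are inactive, so \eqref{eq:gap} applies. What is left of $I$ has length at most $L$. By \eqref{eq:submult}, the sum over all types is at most
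\[
C2^{2E}Z_W(L)\sum_{p\ge0}\Bigl(rJ\cdot C2^{2E}\sum_{k\ge k_1}2^{-\gamma k/2}\Bigr)^p,
\]
where $p$ is the number of pieces. The expression in parentheses tends to $0$, which proves \eqref{eq:claimL2}.

By Lemma \ref{lem:resonant}(i), any interval of length at most $n$ can be cut into $O(J)$ intervals, each of which either has length at most $L$ or is as in the claim. Thus $\log Z_W(n)\le CJ(E+\log Z_W(L))$, with $\log L\le l^{6\delta}$. Since $\delta$ is arbitrary, Lemma \ref{lem:recursion} finishes the proof.
\end{proof}

\section{From $L^2$ to $L^q$}\label{sec:Lq}

In this section, costs, bad times and resonant times refer to $\kappa^3$. We write $\rho_I=\rho_I^3$, and intervals of times have integer endpoints.

\subsection{Preliminary lemmas}

Fix $T\ge16$ such that $\mu_I$, $\nu_I$ and $\rho_I$ are supported in $[-T2^{b-2},T2^{b-2}]$ whenever $I\subset(-\infty,b)$. We say that a function \emph{lives at scale $b$} if it is supported in $[-T2^{b-1},T2^{b-1}]$. We index $L^p$ norms by $u=1-1/p\in[0,1)$, and put
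\[
\|f\|_{u,b}=(T2^b)^u\|f\|_{p}.
\]
This is log-convex in $u$, and it is non-decreasing in $u$ if $f$ lives at scale $b$. Let $\phi$ be a smooth probability density supported in $[-1,1]$, and put $\phi_s(y)=2^{-s}\phi(2^{-s}y)$ and $\psi_s=\phi_s-\phi_{s+1}$. Define
\[
N_u([a,b))=\|\mu_{[a,b)}*\phi_a\|_{u,b},\qquad d_u(s,m)=\|\mu_{[s,s+m)}*\psi_s\|_{u,s+m},
\]
and let $N_u(n)$ be the supremum of $N_u(I)$ over $|I|\le n$ and all scalings. Let $\mathcal U$ be the set of $u\in(0,1)$ for which $q=1/(1-u)$ satisfies \eqref{eq:super}. It is an open interval with left endpoint $0$. We will prove:

\begin{thm}\label{thm:Lq}
For every $u\in\mathcal U$ we have $\log N_u(n)\le(\log n)^{o(1)}$.
\end{thm}

For $I=[a,b)$ we have
\begin{equation}\label{eq:Ndyadic}
N_u(I)\asymp2^{u|I|}\Bigl(\sum_{Q\in\mathcal D_{-a}}\mu_I(Q)^p\Bigr)^{1/p}.
\end{equation}
If $g$ lives at scale $a$, then the functions $\mu_I|_Q*g$ have supports of bounded overlap. Hence
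\begin{equation}\label{eq:diag}
\|\mu_I*g\|_{u,b}\le CN_u(I)\,\|g\|_{u,a}.
\end{equation}
In particular $1\le N_u(I)\le C2^{|I|}$, and $N_u(I\cup J)\le CN_u(I)N_u(J)$ for adjacent intervals. These constants are independent of $u$.

\begin{lemma}\label{lem:startq}
For $u\in\mathcal U$ we have $\log N_u(n)=o(n)$.
\end{lemma}

\begin{proof}
Only $t_i$ modulo powers of $\theta_i$ matters, so we may take $t_i\in[1,\theta_i]$. Fix $\e>0$ and such a pair of scalings. By \eqref{eq:Shm} and \eqref{eq:Ndyadic}, there is $m$ with $CN_u([-m,0))\le2^{\e m}$ for all scalings within $2^{-m}$ of this pair. By compactness, finitely many values of $m$ serve all scalings. A translation of time amounts to a change of scalings. So we can cut any interval, starting from the right, into pieces of this kind and a bounded remainder. Submultiplicativity gives $N_u(n)\le C_\e2^{\e n}$.
\end{proof}

\begin{lemma}\label{lem:absorb}
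There is $c_0>0$ such that the following holds. Let $a\le a'\le b$, and suppose that there are integers $m_s\in[1,b-s]$ with $\sum_{a\le s<a'}d_u(s,m_s)\le c_0$. Then
\[
N_u([a,b))\le2\max_{a'\le s\le b}N_u([s,b)).
\]
\end{lemma}

\begin{proof}
Let $N^*=\max_{a\le s\le b}N_u([s,b))$. For $a\le s_0<a'$, write $\phi_{s_0}=\phi_{a'}+\sum_{s_0\le s<a'}\psi_s$. Convolution with a probability measure does not increase norms, so \eqref{eq:diag} gives
\[
N_u([s_0,b))\le N_u([a',b))+\sum_{s}\|\mu_{[s,b)}*\psi_s\|_{u,b}\le N_u([a',b))+Cc_0N^*.
\]
Take $c_0=1/(2C)$.
\end{proof}

From now on $u_0=\alpha/2$.

\begin{lemma}\label{lem:decay}
We have $d_{u_0}(s,m)\le CZ(m)2^{-cK^*(s,m)}$. Consequently, for $0<u<v<1$,
\begin{equation}\label{eq:interp}
d_u(s,m)\le CZ(m)N_v(m)\,2^{-c(1-u/v)K^*(s,m)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[s,s+m)$ and $f=\nu_I*\rho_I*\psi_s$. If $\xi$ is born at $\sigma$, then
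\[
|\wh\psi_s(\xi)|\le\frac{C2^{-|\sigma-s|}}{1+2^s|\xi|},\qquad\kappa^3_I(\xi)\ge K(\sigma,m)-C(|\sigma-s|+1).
\]
By \eqref{eq:noise}, $|\wh\rho_I\wh\psi_s|(\xi)\le C2^{-cK^*(s,m)}/(1+2^s|\xi|)$. Plancherel and \eqref{eq:intY} give $\|f\|_{1/2,s+m}\le CY(\nu_I,I)2^{-cK^*(s,m)}$. Since $\|f\|_1\le2$, we have $\|f\|_{u_0,s+m}\le2\|f\|_{1/2,s+m}^\alpha$. Taking expectations proves the first claim. For the second, interpolate between $d_0\le d_{u_0}$ and $d_v(s,m)\le CN_v(m)$.
\end{proof}

\subsection{Blocks of digits improve integrability}

In the next lemma the function $g$ may oscillate down to scale $2^a$, far below the smallest scale $2^{a'}$ of the block.

\begin{lemma}\label{lem:improve}
There is $c_1>0$ such that the following holds. Let $a\le a'\le b-2$, and suppose that no frequency born in $[a,b)$ is quiet on $B=[a',b)$. If $g$ lives at scale $a'$, then
\[
\|\mu_B*\phi_a*g\|_{u_0+c_1,b}\le CZ(|B|)\,\|g\|_{u_0,a'}.
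\]
\end{lemma}

\begin{proof}
Put $Y=Y(\nu_B,B)$ and $f=\nu_B*g$. The large sieve gives $\sum_{Q\in\mathcal D_{a'}}\sup_Q|\wh g|^2\le C2^{a'}\|g\|_2^2$. Together with \eqref{eq:intY}, this yields $\|f\|_{1/2,b}\le CY\|g\|_{1/2,a'}$.

The functions $f$ and $\rho_B*\phi_a*f$ live at scale $b$. Expand them in Fourier series on $\R/T2^b\Z$, with its probability Haar measure. For $j\in\Z$ and $k\ge1$, the frequencies in $2^{-a}[j,j+1)$ with $\kappa^3_B\in[k-1,k)$ form a union of $O(1)$ sets which are $[a,b)$-separated. Lemma \ref{lem:bonami} with $r=2$ shows that a trigonometric polynomial $F$ with spectrum in one of these sets has $\|F\|_4\le C^k\|F\|_2$. By H\"older's inequality, $\|F\|_{p_0}\le2^{\gamma k}\|F\|_2$ for some fixed $p_0>2$. On the same set, $|\wh\rho_B\wh\phi_a|\le C2^{-2\gamma k}(1+|j|)^{-2}$. Summing over $j$ and $k$,
\[
\|\rho_B*\phi_a*\nu_B*g\|_{1-1/p_0,b}\le C\|f\|_{1/2,b}\le CY\|g\|_{1/2,a'}.
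\]
The same operator is a contraction on $L^1$. By the Riesz--Thorin theorem, it maps $\|\cdot\|_{u_0,a'}$ to $\|\cdot\|_{u_0+c_1,b}$ with norm at most $CY^\alpha$, where $c_1=\alpha(1/2-1/p_0)$. Now take expectations.
\end{proof}

The following proposition is the key step. Unlike in \eqref{eq:interp}, the coefficient of $K^*$ does not tend to $0$ as $u$ approaches $v$, and no $L^p$ bound is assumed on the initial interval $[s,b_0)$.

\begin{prop}\label{prop:chain}
Let $n$ be large, let $0<u<v<1$, and let $J,m$ be integers with $1/(c_1(v-u))\le J\le\Lambda\le m$. Suppose that $s$ is not $m\Lambda^j$-resonant for any $0\le j<J$. Let $b_0,\dots,b_J\le s+n$ be integers with $b_j-s\in[m\Lambda^j/2,m\Lambda^j]$. Suppose that $E\ge1$ satisfies
\[
Z(n)\le2^E\quad\text{and}\quad N_v([b_j,b_{j+1}))\le2^E\quad(0\le j<J).
\]
Then, with constants independent of $u$ and $v$,
\[
d_u(s,b_J-s)\le2^{CJE-cK^*(s,b_0-s)}.
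\]
\end{prop}

\begin{proof}
Put $\vartheta=v-u$, and consider the operators $\mathcal T_jg=\mu_{[b_j,b_{j+1})}*\phi_{s-2m}*g$. They take functions living at scale $b_j$ to functions living at scale $b_{j+1}$. By \eqref{eq:diag}, $\mathcal T_j$ has norm at most $C2^E$ from index $w'$ to index $w'$, for every $w'\in[0,v]$. By Lemmas \ref{lem:resonant}(ii) and \ref{lem:improve}, it has norm at most $C2^E$ from index $u_0$ to index $u_0+c_1$. Every $w\in[u_0,u]$ can be written as $\vartheta u_0+(1-\vartheta)w'$ with $w'\in[0,v]$. By Riesz--Thorin, $\mathcal T_j$ has norm at most $C2^E$ from index $w$ to index $w+c_1\vartheta$.

Start from $\mu_{[s,b_0)}*\psi_s$ at index $\min(u_0,u)$, where Lemma \ref{lem:decay} applies. Apply $\mathcal T_0,\dots,\mathcal T_{J-1}$, passing each time from index $w$ to index $\min(w+c_1\vartheta,u)$. Since $Jc_1\vartheta\ge1$, we end at index $u$, and
\[
\|\mu_{[s,b_J)}*\psi_s*\phi_{s-2m}^{*J}\|_{u,b_J}\le2^{CJE-cK^*(s,b_0-s)}.
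\]
It remains to remove the smoothing. The function $g=\psi_s-\psi_s*\phi_{s-2m}^{*J}$ lives at scale $s$, and $\|g\|_{u,s}\le CJ2^{-2m}$. Also $N_u([s,b_J))\le2^{m+CJE}$, by the trivial bound on $[s,b_0)$. By \eqref{eq:diag} the error is at most $2^{CJE-m}$. This is acceptable because $K^*(s,b_0-s)\le Cm$.
\end{proof}

\subsection{Intervals without bad times}

\begin{prop}\label{prop:clean}
Fix $0<u<v<1$, and let $n$ be large. Suppose that $E\ge1$, that $N_v(l)$ and $Z(n)$ are at most $2^E$, and that $E\LL^7\le k_0\le l$. Let $I=[a,b)$ have length at most $n$ and contain no $k_0$-bad time. Then $N_u(I)\le2^{E+1}$, and there are $m_s\in[1,b-s]$ such that
\[
\sum_{a\le s<b-l}d_u(s,m_s)^{1/2}\le1.
\]
\end{prop}

\begin{proof}
Let $R=\lceil\LL^3\rceil$, and let $v_0>\dots>v_R$ be equally spaced, with $v_0=(u+v)/2$ and $v_R=u$. Let $J=\lceil1/(c_1(v_0-v_1))\rceil=O(\LL^3)$. By \eqref{eq:interp}, there is $c_2>0$ such that
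\begin{equation}\label{eq:base}
d_{v_0}(s,l)\le2^{-c_2k_0}\quad\text{whenever $s$ is not bad.}
\end{equation}
Define $L_0=\lceil2^{c_2k_0/8}\rceil$ and $L_{i+1}=\lceil L_i^{1+1/\LL^2}\rceil$. Then
\[
L_R\ge n,\qquad L_i\Lambda^J\le L_{i+1},\qquad L_{i+3}\le L_i^{1+4/\LL^2}.
\]
We prove by induction on $i=0,\dots,R$ that both conclusions hold, with $v_i$ in place of $u$, when $|I|\le L_{i+2}$.

Let the \emph{level} of an integer $s\in[a,b-l)$ be the largest $j\in\{0,\dots,i-1\}$ such that $s+L_{j+1}\le b$ and $s$ is not $L_j\Lambda^{j'}$-resonant for any $0\le j'<J$. If there is no such $j$, the level is $-1$. The times of level $j$ are covered by $J+1$ intervals of length $L_{j+3}$. For $j=i-1$ this holds because $|I|\le L_{j+3}$. For smaller $j$, one of the two conditions fails at $j+1$, and we use Lemma \ref{lem:resonant}(i).

At level $-1$, take $m_s=l$. By \eqref{eq:base}, these times contribute at most $(J+1)L_22^{-c_2k_0/2}\le2^{-c_2k_0/8}$ to the sum. At level $j\ge0$, apply Proposition \ref{prop:chain} with indices $v_{j+1}<v_j$, with $m=L_j$, and with $b_{j'}=s+m\Lambda^{j'}$. The inductive hypothesis bounds the blocks by $2^{E+1}$. Taking for $m_s$ the better of $l$ and $L_j\Lambda^J$, we obtain
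\[
d_{v_i}(s,m_s)^2\le2^{-c_2k_0}\cdot2^{CJE-cK^*(s,L_j)}.
\]
By Lemma \ref{lem:sum}, the times of level $j$ contribute at most
\[
(J+1)\,2^{\LL^3+CJE-c_2k_0/4}\le2^{-c_2k_0/8}.
\]
The whole sum is thus at most $(R+1)2^{-c_2k_0/8}$, which tends to $0$. Lemma \ref{lem:absorb} with $a'=\max(a,b-l)$ gives $N_{v_i}(I)\le2N_v(l)\le2^{E+1}$.
\end{proof}

\begin{cor}\label{cor:subpoly}
For $u\in\mathcal U$ we have $\log N_u(n)\le n^{o(1)}$.
\end{cor}

\begin{proof}
Pick $v\in\mathcal U$ with $v>u$. First take $k_0=\delta l$, with $\delta>0$ so small that Lemma \ref{lem:bad} gives at most $n^{1/2}$ bad times. By \eqref{eq:interp}, Lemma \ref{lem:startq} and Theorem \ref{thm:L2}, $d_u(s,l)\le n^{-2c}$ at all other times, for some $c>0$. By Lemma \ref{lem:absorb}, an interval of length at most $n^c$ without bad times has $\log N_u=O(l)$. Cutting an interval of length $n$ into $O(n^{1/2}+n^{1-c})$ such intervals and unit intervals, we get $\log N_u(n)\le n^{1-c'}$ for large $n$, with $c'=c'(u)>0$.

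This holds for every element of $\mathcal U$. Using it for $v$, we can apply Proposition \ref{prop:clean} with $E=l^{1-c'}$ and $k_0=l^{1-c'/2}$, where now $c'=c'(v)\in(0,1)$. There are only $n^{o(1)}$ bad times. Cutting them out proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Lq}}

It remains to deal with the bad times. Proposition \ref{prop:chain} applies to a bad time once the bad times in its blocks have been dealt with, so we proceed in rounds. Each round doubles the size of the clusters that we can handle.

Fix $u<v$ in $\mathcal U$ and a small $\delta>0$. Put
\[
k_0=l^\delta,\quad E=l^{\delta/2},\quad M=\lceil2^{l^{2\delta}}\rceil,\quad R=\lceil l^{2\delta}\rceil+2,\quad A=\lceil l^{4\delta}\rceil,\quad L_j=\Lambda^{2Aj}.
\]
An interval of length $n$ has at most $M<2^{R-1}$ bad times. Let $v_0>\dots>v_R$ be equally spaced from $(u+v)/2$ to $u$, and let $J=\lceil1/(c_1(v_0-v_1))\rceil=O(l^{2\delta})$. By Corollary \ref{cor:subpoly} and Theorem \ref{thm:L2}, Proposition \ref{prop:clean} applies with $v_0$ in place of $u$.

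For $1\le j\le R$, call $s$ \emph{$j$-clean} if $d_{v_j}(s,m)\le2^{-l^{3\delta}}$ for some $1\le m\le L_j$. If $b-a\le n$, $a\le a'\le b-L_j$ and all integers in $[a,a')$ are $j$-clean, then
\begin{equation}\label{eq:cleaned}
N_{v_j}([a,b))\le2\max_{a'\le s\le b}N_{v_j}([s,b)).
\end{equation}
Indeed, the bad times cut $[a,b)$ into at most $M+1$ intervals as in Proposition \ref{prop:clean}. This provides a length $m_s$ for all but $(M+1)(l+1)$ times. For each $s\in[a,a')$, use the better of that length and the one given by cleanness. Since $\min(x,y)\le\sqrt{xy}$, the sum in Lemma \ref{lem:absorb} is at most $(M+1)(l+2)2^{-l^{3\delta}/2}\le c_0$.

Now let $I=[a,b)$ have length in $[2L_R,n]$ and contain no $\Lambda^i$-resonant time for $1\le i\le2AR$.

\smallskip
\noindent\emph{Claim.} Let $1\le j\le R$. If $[s,s+2L_j)\subset I$ contains fewer than $2^{j-1}$ bad times, then $s$ is $j$-clean.
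\smallskip

We argue by induction on $j$. Let $m=L_{j-1}\Lambda^A$. Then $m\ge4(M+1)L_{j-1}$ and $m\Lambda^J\le L_j$. So we can choose $b_0,\dots,b_J$ as in Proposition \ref{prop:chain}, such that no interval $[b_i-L_{j-1},b_i)$ contains a bad time. We check that either $s$ is already $j$-clean, or
\begin{equation}\label{eq:blocks}
N_{v_{j-1}}([b_i,b_{i+1}))\le2^{E+2}\qquad(0\le i<J).
\end{equation}
For $j=1$ the blocks contain no bad times, and \eqref{eq:blocks} follows from Proposition \ref{prop:clean}. Let $j\ge2$. If $[s,s+2L_{j-1})$ has fewer than $2^{j-2}$ bad times, then $s$ is $(j-1)$-clean, hence $j$-clean. Otherwise $[s+2L_{j-1},s+2L_j)$ has fewer than $2^{j-2}$ bad times, so every integer in $[b_0,b_J)$ is $(j-1)$-clean. Then \eqref{eq:blocks} follows from \eqref{eq:cleaned} with $a'=b_{i+1}-L_{j-1}$, together with Proposition \ref{prop:clean}.

By Lemma \ref{lem:resonant}(iii), $K^*(s,b_0-s)\ge K^*(s,\Lambda^{A-1})\ge\omega^2(A-2)$. Given \eqref{eq:blocks}, Proposition \ref{prop:chain} yields
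\[
d_{v_j}(s,b_J-s)\le2^{CJE-cA}\le2^{-l^{3\delta}},
\]
which proves the claim.

For $j=R$ the hypothesis on the number of bad times always holds. So all integers in $[a,b-2L_R)$ are $R$-clean, and \eqref{eq:cleaned} gives $N_u(I)\le2N_u(2L_R)$. By Lemma \ref{lem:resonant}(i), any interval of length at most $n$ can be cut into $O(AR)$ intervals, each of which either is of this kind or has length at most $CL_R$. Therefore
\[
\log N_u(n)\le Cl^{6\delta}\bigl(\log N_u(CL_R)+1\bigr),\qquad\log(CL_R)\le l^{7\delta}.
\]
Since $\delta$ is arbitrary, Lemma \ref{lem:recursion} completes the proof. \qed

\section{Proofs of the main results}\label{sec:final}

Reflecting $\Delta_2$ if necessary, we assume $t>0$, and we take $t_1=1$, $t_2=t$. If $n_0\ge|\log t|$, then $\mu_{(-\infty,-n_0)}$ is a convolution factor of $\eta_1*S_t\eta_2$.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $u=1-1/q$. Since $\mu_{[-n,-n_0)}$ is a convolution factor of $\eta_1*S_t\eta_2$,
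\[
2^{(q-1)n}\sum_{Q\in\mathcal D_n}(\eta_1*S_t\eta_2)(Q)^q\le C\|\eta_1*S_t\eta_2*\phi_{-n}\|_q^q\le C2^{qn_0}N_u(n)^q.
\]
Now apply Theorem \ref{thm:Lq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u=1-1/q$, and pick $v\in\mathcal U$ with $v>u$. The numbers $a_1,a_2$ that define $\kappa^3$ are now algebraic, so Lemma \ref{lem:stewart} applies. Use half of the exponent in \eqref{eq:interp} for Lemma \ref{lem:stewart} and the other half for Lemma \ref{lem:sum}. With Theorems \ref{thm:L2} and \ref{thm:Lq}, this gives, for large $n$,
\begin{equation}\label{eq:tail}
N_u(4n)\sum_{-4n\le s<-2n}d_u(s,n)\le2^{(\log n)^{o(1)}-c\log n/\log\log n}.
\end{equation}
The right-hand side is summable along $n,2n,4n,\dots$. Let $\mu=\mu_{(-\infty,-n)}$. In the sense of distributions,
\[
\mu=\mu*\phi_{-2n}+\sum_{s<-2n}\mu*\psi_s .
\]
By \eqref{eq:diag} and \eqref{eq:tail}, the series converges absolutely in $L^q$. So for large $n$ the measure $\mu$ has a density $f_n$, with
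\begin{equation}\label{eq:fn}
\|f_n\|_{u,-n}\le N_u(n)+1.
\end{equation}
Since $\mu$ is a convolution factor of $\eta_1*S_t\eta_2$, the latter has a density in $L^q$. The last assertion follows by taking $q$ close to $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slices}]
Let $\eta=\eta_1\times\eta_2$ and $\pi(x,x')=x+tx'$, and let $f$ be the density of $\pi\eta$. Balls of radius $\delta$ centered in $A_1\times A_2$ have measure $\asymp\delta^{1+\beta}$. Hence
\[
\delta^{1+\beta}\mathcal N_\delta(A_1\cap(y-tA_2))\le C\int_{y-C\delta}^{y+C\delta}f.
\]
The supremum in the statement has compact support and is bounded by a multiple of the Hardy--Littlewood maximal function of $f$. This proves the first claim, and also the upper bound on the dimension for almost all $y$.

For the lower bound, let $\eta_y$ be the conditional measures of $\eta$ on the fibers of $\pi$. Fixing the digits that do not occur in $\mu_{(-\infty,-n)}$ partitions $A_1\times A_2$, up to null sets, into sets $Q$ of diameter $\asymp2^{-n}$ and measure $\asymp2^{-(1+\beta)n}$. A ball of radius $2^{-n}$ meets $O(1)$ of them. For almost all $y$ we have $\eta_y(Q)f(y)=\eta(Q)f_n(y-y_Q)$, with suitable translations $y_Q$. By \eqref{eq:fn} with $q=2$,
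\[
\int\sum_Q\eta_y(Q)^2f(y)^2\,dy\le C2^{-(1+\beta)n}\|f_n\|_2^2\le2^{-\beta n+o(n)}.
\]
So for almost all $y$ with $f(y)>0$, the measure $\eta_y$ has finite energy of every order less than $\beta$. It is carried by an affine copy of $A_1\cap(y-tA_2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sets}]
We use the approximation argument of \cite{PS}. For small $\delta$, the set $A_i$ contains at least $\delta^{-\hdim A_i+o(1)}$ disjoint cylinders with contraction ratios of size $\asymp\delta$. These ratios take only $\delta^{-o(1)}$ values, so we may assume that they all equal some $r_i'$. Take the $N$-fold compositions of the corresponding maps, with $N$ even, and follow each by the second iterate of the map with ratio $r_i$. This gives a homogeneous system with algebraic coefficients, strong separation and ratio $\lam_i=(r_i')^Nr_i^2$. Its attractor lies in $A_i$, and has dimension as close to $\hdim A_i$ as we wish if $\delta$ is small and $N$ is large.

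In the exterior square of $\R$ over $\Q$, the element $\log\lam_1\wedge\log\lam_2$ is a polynomial in $N$ with non-zero constant term. So $\log\lam_1/\log\lam_2\notin\Q$ for large $N$. Apply Theorem \ref{thm:main} to the uniform self-similar measures of the two systems.
\end{proof}

\end{document}
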